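# Families of stable pairs in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic $p$, a limit of stable pairs may become stable only after taking its $S_2$-hull. We introduce a weakening of flatness that allows such limits, and prove that complete families of this kind are parametrized by proper algebraic stacks. It follows that, over $\mathbb Z[1/2]$ and in every dimension, boundedness and stable reduction are the only obstructions to a proper moduli stack of stable pairs.

**Contents**

1. Sections over big open sets
2. Flatness at mild points
3. Algebraization of formal families
4. Versal rings
5. Representability theorems

The moduli theory of stable pairs over $\mathbb Q$ was completed by the notion of K-flatness [Kol19], which specifies how far the divisorial part of a family may be from being flat. In characteristic $p$ the underlying varieties cause a similar problem. For every $p$, Kollár [Kol23b] constructs a locally stable family of 3-fold pairs over $\mathbb A^1$ whose central fiber is not $S_2$. The normalization of this fiber is stable, but its Hilbert polynomial differs from that of the general fiber. Both obvious moduli functors therefore fail.

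- If we insist on flat families with stable fibers, then limits do not exist.
- If we admit the non-$S_2$ fibers as new objects, then one stable pair gives several points of the moduli space.

Kollár suggests that a proper moduli space may exist nonetheless, and leaves open which families it should parametrize [Kol23b, Rem. 2]. We propose an answer in Definition 3 and prove its representability in Theorems 7 and 9.

Fix $n\ge 2$ and a positive rational number $c$ with denominator $r$. All schemes are over $\Lambda=\mathbb Z[1/N]$, where $N$ is even. A *stable pair* is a projective, semi-log-canonical (slc) pair $(X,cD)$ of pure dimension $n$ over an algebraically closed field, where $D$ is a $\mathbb Z$-divisor and $K_X+cD$ is ample.

**Definition 1** (Mild points). A point $x$ of a pair $(X,D)$ over an algebraically closed field is *mild* if one of the following holds.

1. $X$ is smooth at $x$.
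2. $x\notin\operatorname{Supp}D$, and $X$ is étale locally a hypersurface $uv=\phi(z_1,\dots,z_{n-1})$.

The singularities in (2) are the hypersurface singularities whose Hessian has rank $\geq2$. This is an open condition in flat families. Since 2 is invertible, nodes are mild, so a stable pair is mild outside codimension 2.

**Definition 2** (Models). A *model* over a Noetherian scheme $S$ consists of a projective morphism $f:X\to S$, an open subset $j:V\hookrightarrow X$ and an effective relative Cartier divisor $D\subset V$ such that

1. $V\to S$ is flat, and its geometric fibers $(V_s,D_s)$ are nonempty, mild and of pure dimension $n$,
2. $V$ is *big*, that is, the fibers of $X\setminus V$ have dimension $\le n-2$, and
3. some power of $L:=\omega_{V/S}^{r}(rcD)$ extends to an $f$-ample line bundle.

An isomorphism of models is an isomorphism of the pairs $(V,D)$ between big open subsets. Two isomorphisms are identified if they agree on a big open subset.

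By (13.3) we may replace $X$ by $\operatorname{Spec}_X j_*\mathcal O_V$, and we always do so. Then $X$ is the relative Proj of the section ring of $L$. For $T\to S$, the same replacement turns $X\times_ST$ into the *hull pull-back* $X^H_T$. For a point $s$, the scheme $X_s^H$ is the $S_2$-hull of the fiber $X_s$. We say that the pair $(X^H_s,cD_s)$ *occurs over* $S$.

**Definition 3** (M-flatness and stable families). A *trait* is the spectrum of a complete DVR with algebraically closed residue field.

1. A model over $S$ is *locally stable* if, for every trait $T\to S$ and every sufficiently large finite extension $T'$ of $T$, the pair $(X^H_{T'},X_0+cD_{T'})$ is slc. Here $X_0$ is the central fiber.
2. A model is *M-flat* if $V$ can be chosen so that $V_s$ is the whole mild locus of $(X^H_s,D_s)$ for every geometric point $s$. We denote this open set by $U$.
3. Let $S$ be of finite type over $\Lambda$. A *stable family* over $S$ is a locally stable, M-flat model whose restriction to $S_{\mathbb Q}$ is a family of stable pairs in the sense of [Kol19, Def. 10].

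The letter M stands for mild. Condition (1) is the usual notion of local stability [Kol23a, Chap. 4]. It is phrased so that we need not know how it behaves under wild base change; see [BP26] for that question. By (3), in characteristic 0 the morphism $f$ is flat with $S_2$ fibers and $D$ is K-flat. We write $\mathcal{SP}_{\mathbb Q}$ for the stack of these families.

### Good properties of M-flatness

Like K-flatness, M-flatness is no restriction over reduced schemes.

**Theorem 4.** *Every locally stable model over a reduced $\Lambda$-scheme of finite type is a stable family.*

**5** (Comparison with flatness). A K-flat divisor is relatively Cartier on the smooth locus [Kol19, 5]. So a model is M-flat if $f$ is flat with $S_2$ fibers and $D$ is K-flat. Conversely, an M-flat family of everywhere mild pairs is flat. The 3-fold degenerations of [Kol23b] are locally stable models, hence stable families by (4).

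**6** (Functoriality). Stable families are preserved by hull pull-back. They satisfy étale descent, since $X$ and $U$ are canonical. Passing to limits of affine base schemes, we get a limit preserving étale stack $\mathcal M$ on all $\Lambda$-schemes. Its diagonal is finite by (16). The pairs of volume $(K_X+cD)^n=v$ form an open and closed substack $\mathcal M(v)$.

Our main result is the following. It is proved in (28).

**Theorem 7.** *Let $W$ be a $\Lambda$-scheme of finite type with a stable family such that $W\to\mathcal M$ is proper. (This holds whenever $W$ is proper over $\Lambda$.)*

1. *There is a smallest closed substack $\mathcal M_W\subset\mathcal M$ through which $W$ factors. It is an algebraic stack of finite type with finite diagonal, and $W\to\mathcal M_W$ is proper and surjective.*
2. *Let $S\to\mathcal M$ be a stable family, with $S$ of finite type, such that every pair occurring over $S$ also occurs over $W$. Then $S$ factors through a closed algebraic substack of finite type that is a nilpotent thickening of $\mathcal M_W$.*

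Combining (4), (7) and [KM97], we see that every locally stable model over a reduced, proper $W$ has a moduli map. It goes to a proper algebraic space, and its geometric fibers are exactly the isomorphism classes of the pairs $(X^H_w,cD_w)$.

### Application to moduli spaces of pairs

Fix $v$, and let $B$ be either $\operatorname{Spec}\Lambda$ or $\operatorname{Spec}\mathbb F_p$ with $p\nmid N$.

**Definition 8.** We consider two standard conjectures about stable pairs of volume $v$ over $B$.

1. *Boundedness.* There is a locally stable model over a reduced $B$-scheme of finite type over which all these pairs occur.
2. *Stable reduction.* Take a locally stable model over an integral $B$-scheme of finite type with function field $K$. After a finite extension $K'/K$, its generic fiber extends to a locally stable model over some projective, integral $B$-scheme with function field $K'$.

Both hold over $\mathbb Q$; see [Kol23a]. By [Kol23b], the functor of flat families fails to be proper in characteristic $p$ whether they hold or not. For stable families nothing further is needed.

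**Theorem 9.** *The following are equivalent.*

1. *Boundedness and stable reduction hold over $B$.*
2. *There is a closed substack $\mathbf M\subset\mathcal M(v)_B$ that is a proper algebraic stack over $B$, and whose geometric points are exactly the stable pairs of volume $v$.*

*Every such $\mathbf M$ has finite diagonal and a proper coarse moduli space. For reduced $S$ of finite type, $\mathbf M(S)$ is the groupoid of all locally stable models of volume $v$ over $S$.*

*One can choose $\mathbf M$ to contain any given stable family of volume $v$ over a $B$-scheme of finite type. If $B=\operatorname{Spec}\Lambda$, one can also arrange that $\mathbf M_{\mathbb Q}=\mathcal{SP}_{\mathbb Q}(v)$.*

Earlier constructions outside characteristic 0 use flat families and mainly concern surfaces; see [HK19, Pat17, ABP24].

### Problems and questions

**10** (What is not proved). Theorems 4 and 7 are unconditional. We prove neither boundedness nor stable reduction, so the existence of the full stack $\mathbf M$ remains conditional on (8). We do not address projectivity. Characteristic 2 is excluded because inseparable nodes are not mild.

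**11** (Nilpotent structure). If (8) holds, then $\mathcal M(v)_B$ is the union of the proper stacks $\mathbf M$, which differ only in their nilpotents. If flat, K-flat families form a stack of finite type, its closure is a canonical choice of $\mathbf M$. Is there an intrinsic description of the families in this closure?

**12** (Description of the sections). Section 1 develops the linear algebra of models, along the lines of the theory of hulls in [Kol23a, Chap. 9]. Theorem 4 is proved in Section 2. Algebraicity rests on a criterion of Emerton and Gee [EG21], which requires certain versal rings to be Noetherian and effective. Effectivity is established in Section 3 and the Noetherian property in Section 4. Section 5 treats non-reduced bases and completes the proofs.

## 1. Sections over big open sets

We repeatedly use the following Hartogs property. Let $V\to\operatorname{Spec}R$ be flat with $S_2$ fibers, $F$ a vector bundle on $V$ and $M$ an $R$-module. Then sections of $F\otimes_RM$ extend uniquely across closed subsets of fiberwise codimension $\geq2$.

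**Lemma 13.** *Let $V\subset X\to\operatorname{Spec}R$ satisfy (2.1–2), and let $F$ be a vector bundle on $V$.*

1. *There is a finite $R$-module $Q(F)$, compatible with base change, such that $H^0(V,F\otimes M)=\operatorname{Hom}_R(Q(F),M)$ for all $R$-modules $M$.*
2. *The vanishing of a section of $F$ is represented by a closed subscheme of $\operatorname{Spec}R$.*
3. *The sheaf $j_*F$ is coherent. For every ideal $\mathfrak m\subset R$, the maps $(j_*F)/\mathfrak m^i\to j_*(F/\mathfrak m^i)$ form an isomorphism of pro-systems.*

Proof. The claims are local on $R$, so we may choose a finite morphism $\pi:X\to\mathbb P^n_R$. The open set $P^\circ:=\mathbb P^n_R\setminus\pi(X\setminus V)$ is big. Mild fibers are Cohen–Macaulay, so $\pi_*F$ is locally free on $P^\circ$.

Extend its dual to a coherent sheaf on $\mathbb P^n_R$, take a presentation by sums of line bundles, and dualize. We get a map $\kappa:\mathcal O(a)^\alpha\to\mathcal O(b)^\beta$ such that
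$$\pi_*j_*(F\otimes M)=\ker(\kappa\otimes M)$$
for every $M$. This holds on $P^\circ$ by construction, hence everywhere by the Hartogs property.

For (1), take $Q(F)$ to be the cokernel of the transpose of $H^0(\kappa)$. Then (2) follows, and (3) is the Artin–Rees lemma for $\kappa$. ∎

**Lemma 14.** *Let $X\to S$ be a model and $T$ a Noetherian $S$-scheme. Then $X^H_T\to X\times_ST$ is a finite universal homeomorphism.*

Proof. The map is finite by (13.3). It suffices to prove that $X^H_s\to X_s$ is bijective for geometric points $s$, since this then applies to both $X$ and $X^H_T$.

Every irreducible component of $X$ meets $V$. By semicontinuity, every irreducible component of $X_s$ has dimension $n$. Thus $V_s$ is dense in $X_s$, which gives surjectivity.

For injectivity, make a flat base change so that $S=\operatorname{Spec}R$, where $(R,\mathfrak m)$ is local with residue field $k(s)$. Choose $\pi$ as in (13) and henselize $\mathbb P^n_R$ at a closed point $y$. The points of $X^H_s$ over $y$ give idempotents of $j_*(\mathcal O_V/\mathfrak m)$. These lift uniquely to every $j_*(\mathcal O_V/\mathfrak m^i)$. By (13.3) they come from $\mathcal O_{X_s}$, so the points have distinct images. ∎

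**Corollary 15.** *Let $X\to W$ be a stable family, $T$ a Noetherian $\mathbb Z_{(p)}$-scheme over $W$, and $m$ sufficiently divisible.*

1. *Every section of $L^m$ on $U_T$ has a power that extends to $X\times_WT$.*
2. *Assume that $T$ is affine. There is an $a$ such that, for every surjection of modules $M\to M''$, the cokernel of $H^0(U_T,L^m\otimes M)\to H^0(U_T,L^m\otimes M'')$ is killed by $p^a$.*

Proof. The section in (1) extends to $X^H_T$. Locally, $X^H_T\to X\times_WT$ is given by a finite universal homeomorphism $A\to A'$. By (3.3) it becomes an isomorphism after inverting $p$, so the image of $A$ contains $p^aA'$ for some $a$.

Modulo $p$, every element of $A'$ has a $p^e$-th power in the image [Kol97, 6.6]. Raising to a further power of $p$, the same holds in $A'$. The kernel of $A\to A'$ is nilpotent and killed by a power of $p$. Hence any two preimages have the same $p^e$-th power for $e\gg1$, and the local preimages of a high power glue. (Compare [Wit22].)

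For (2), note that $Q(L^m)[1/p]$ is projective, by flatness in characteristic 0 and Serre vanishing. So multiplication by some $p^a$ on $Q(L^m)$ factors through a free module. ∎

**Proposition 16.** *Let $X_1,X_2$ be models over $S$. Then $\operatorname{Isom}_S(X_1,X_2)$ is represented by a quasi-affine $S$-scheme of finite type. If both models are locally stable, it is finite over $S$.*

Proof. Locally on $S$, choose sections $y_0,\dots,y_n$ of some $L_2^m$ giving a finite morphism $\pi_2:X_2\to\mathbb P^n_S$. By (13.1), the $(n+1)$-tuples $\sigma$ of sections of $L_1^m$ are parametrized by an affine $S$-scheme of finite type. Let $\mathbf A$ be the open subset over which $\sigma$ has no common zero on the hull pull-back of $X_1$.

Over $\mathbf A$ we get a finite morphism $\pi_1$ to $\mathbb P^n_{\mathbf A}$. The sheaves $\mathcal A_i:=\pi_{i*}\mathcal O$ and $\mathcal I_i:=\pi_{i*}\mathcal O(-D_i)$ are locally free on a big open set.

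An isomorphism $\varphi$ over $T$ is the same as a point $\sigma\in\mathbf A(T)$, together with linear maps $\mathcal A_1\rightleftarrows\mathcal A_2$ and $\mathcal I_1\rightleftarrows\mathcal I_2$, subject to three conditions. The first two maps are mutually inverse algebra homomorphisms, the last two are their restrictions, and $\varphi^*y=\sigma$. By (13.1–2), these data are represented by an affine $\mathbf A$-scheme of finite type.

It remains to check the valuative criterion of properness. We may assume that $S$ is a trait and that both pairs in (3.1) are slc. The argument is the usual one [Kol23a, 11.40].

View a section of $L^m$ on the generic fiber as a rational pluricanonical form. If it extends over $X_i$, then, as a form on the pair (3.1), it has at most logarithmic poles along every vertical divisor of every normal birational model. The converse holds since $X_i$ is $S_2$ and its central fiber is generically reduced. This criterion is birationally invariant, so an isomorphism of the generic fibers identifies the two section rings.

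Finally, a proper, quasi-affine morphism is finite. ∎

**Lemma 17.** *Let $S_0\subset S$ be a nilpotent thickening of $\Lambda$-schemes of finite type, and let $X_0\to S_0$ be a stable family. Let $(U,D)$ be a flat deformation of $(U_0,D_0)$ over $S$. Assume that over $S_{\mathbb Q}$ it is the mild locus of a family in $\mathcal{SP}_{\mathbb Q}$. Then $(U,D)$ is the mild locus of a stable family over $S$.*

Proof. We only need a compactification as in (2). We may assume that $S$ is affine and that the ideal $I$ of $S_0$ has square zero.

Let $A_0$ be the section ring of a sufficiently divisible power of $L$ on $U_0$. Choose homogeneous $\mathcal O_S$-algebra generators $s_i$ of its positive part. The obstruction to lifting sections to $U$ is a derivation
$$\delta:A_0\to\textstyle\bigoplus_m H^1(U_0,L^m\otimes I).$$
It vanishes over $\mathbb Q$ in positive degrees. So some integer $q>0$ kills every $\delta(s_i)$, and then $\delta(s_i^q)=0$.

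Let $g_\ell\in A_0$ be homogeneous equations of $X_0\setminus U_0$. The open sets $(g_\ell\neq0)$ are affine, so every class in the target of $\delta$ is killed by a power of $g_\ell$. Thus $g_\ell^b$ and $g_\ell^bs_i$ also lift for $b\gg1$.

Let $A$ be the graded algebra generated by lifts of all these elements. By Nakayama's lemma, $U\to\operatorname{Proj}A$ is an isomorphism onto the union of the sets $(g_\ell\ne0)$. The map $X_0\to\operatorname{Proj}A$ is finite and surjective, so $U$ is big. ∎

Closed points of $\Lambda$-schemes of finite type have finite residue fields. At such points, (17) identifies the deformation theory of $\mathcal M$ with that of the pair $(U,D)$. In particular, $\mathcal M$ satisfies the Rim–Schlessinger condition.

## 2. Flatness at mild points

Flatness theorems of the following kind go back to [Kol95] in characteristic 0. As in [MS21], we use big Cohen–Macaulay algebras in place of vanishing theorems.

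**Proposition 18.** *Let $X$ be a model over a trait with residue characteristic $p>0$. Then $X_0^H\to X_0$ is an isomorphism on the mild locus.*

Proof. Write $A^+$ for the absolute integral closure of a domain $A$. We use the following result of [HH92] and [Bha20].

(18.1) *If $(A,\mathfrak m)$ is an excellent, henselian local domain with residue characteristic $p$, then $H^i_{\mathfrak m}(A^+)=0$ for $i<\dim A$.*

Since $X$ is $S_2$ and flat over the trait, we have $\mathcal O_{X_0}\subset\mathcal O_{X_0^H}$. The two schemes have the same points by (14). Suppose that a generic point $x$ of the support of the quotient lies in the mild locus.

Let $(O,\mathfrak m)$ and $O'$ be the strict henselizations of $X$ and $X^H_0$ at $x$, and let $t$ be a uniformizer of the trait. The ring $O$ is $S_2$ and equidimensional of dimension $\geq3$. So $H^2_{\mathfrak m}(O)$ has finite length, by Grothendieck's finiteness theorem. Consider the exact sequence
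$$0\to O'/(O/tO)\to H^2_{\mathfrak m}(O)\xrightarrow{\ t\ }H^2_{\mathfrak m}(O)\xrightarrow{\ \rho\ }H^2_{\mathfrak m}(O').$$
If $\rho=0$, then $H^2_{\mathfrak m}(O)=0$ by Nakayama's lemma, a contradiction.

The ring $O'$ is Cohen–Macaulay, so $\rho=0$ if $\dim O'\geq3$. If $\dim O'=2$, there are two cases.

*The ring $O'$ is normal.* Then it is regular or of type $uv=z^e$. Hence it is pure in $O'^+$, and $H^2_{\mathfrak m}(O')\to H^2_{\mathfrak m}(O'^+)$ is injective. The map $O\to O'^+$ factors through $(O/\mathfrak r)^+$ for a minimal prime $\mathfrak r$. So $\rho=0$ by (18.1).

*The ring $O'$ is of type $uv=0$.* Then $O'=O_1\times_{O_C}O_2$, where $O_1,O_2,O_C$ are regular of dimensions $2,2,1$. Let $\mathfrak p_1,\mathfrak p_2\subset\mathfrak q$ be the corresponding primes of $O$. For any maps $O_i^+\to O_C^+$ extending $O_i\to O_C$, set $E':=O_1^+\times_{O_C^+}O_2^+$. We have a diagram with exact rows
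$$\begin{array}{ccccccc}
0&\to&H^1_{\mathfrak m}(O_C)&\to&H^2_{\mathfrak m}(O')&\to&\bigoplus_i H^2_{\mathfrak m}(O_i)\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&H^1_{\mathfrak m}(O_C^+)&\to&H^2_{\mathfrak m}(E')&\to&\bigoplus_i H^2_{\mathfrak m}(O_i^+).
\end{array}$$
The outer vertical maps are injective, hence so is the middle one. It is thus enough to factor $O\to E'$, for one choice of $E'$, through a ring $E$ with $H^2_{\mathfrak m}(E)=0$.

The point $\mathfrak q$ lies over $V$. So the completion of $O_{\mathfrak q}$ is $\mathfrak o[[u,v]]/(uv-\psi)$, where $\mathfrak o$ is a DVR with uniformizer $t$ and $\psi\in t\mathfrak o$.

Assume first that $\psi\neq0$. Then $O_{\mathfrak q}$ is normal. Let $\mathfrak r$ be the minimal prime contained in $\mathfrak q$, and set $E:=(O/\mathfrak r)^+$. By going down, there are primes $P_1,P_2\subset Q$ of $E$ over $\mathfrak p_1,\mathfrak p_2\subset\mathfrak q$. Take $E'=E/P_1\times_{E/Q}E/P_2$.

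Assume next that $\psi=0$. The non-normal locus of $O_{\mathfrak q}$ is defined by a prime $\mathfrak s$, and $(O/\mathfrak s)_{\mathfrak q}$ is a DVR. The normalization of $O_{\mathfrak q}$ has two closed points. Apply going down at each of them. For $i=1,2$ we get a minimal prime $\mathfrak r_i$ and primes $P_i,S_i\subset Q_i$ of $E_i:=(O/\mathfrak r_i)^+$ lying over $\mathfrak p_i,\mathfrak s\subset\mathfrak q$.

Both rings $E_i/S_i$ are absolute integral closures of $O/\mathfrak s$. Since $(O/\mathfrak s)_{\mathfrak q}$ is normal, we can identify them so that $Q_1$ and $Q_2$ correspond. Then
$$E:=E_1\times_{(O/\mathfrak s)^+}E_2\quad\text{maps to}\quad E'=E_1/P_1\times_{O_C^+}E_2/P_2 .$$
By (18.1), $H^2_{\mathfrak m}(E_i)=0$ and $H^1_{\mathfrak m}((O/\mathfrak s)^+)=0$. Therefore $H^2_{\mathfrak m}(E)=0$. ∎

**19** (Proof of Theorem 4). Fix $s\in S$, and let $(R,\mathfrak m,k)$ be the completion of $\mathcal O_{S,s}$. It is reduced. So it embeds in a finite product $C$ of rings of traits, each of whose closed points lies over $s$. Enlarging these traits, we may assume that the pairs in (3.1) are slc over them.

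Identify the points of $X_s$ and $X^H_s$. Let $G\subset X_s$ be an affine open set. If $\operatorname{char}k>0$, assume that $G$ is contained in the mild locus. For an $R$-module $M$ killed by a power of $\mathfrak m$, set
$$\Phi(M):=H^0(V\cap G,\mathcal O_V\otimes M).$$
This functor is left exact.

Over each of the traits, the hull pull-back is flat, and its central fiber is $S_2$ over $G$. This is (18) if $\operatorname{char}k>0$, and [Kol23a, 2.3] otherwise. Hence $\Phi$ is exact on $C$-modules.

Let $J$ be the Jacobson radical of $C$. Let $R_i$ be the image of $R$ in $C/J^i$, and set $N_i:=J^i/J^{i+1}$.

*Claim 19.1.* $\Phi(R_{i+1})\to\Phi(R_i)$ is surjective.

Indeed, lift $g\in\Phi(R_i)$ to $g'\in\Phi(C/J^{i+1})$. Then $g'\in\Phi(R_{i+1}+N_i)$. The map $N_i\to(R_{i+1}+N_i)/R_{i+1}$ is a surjection of $k$-vector spaces, so it splits. We can therefore correct $g'$ by an element of $\Phi(N_i)$ so that it lies in $\Phi(R_{i+1})$. This proves the claim.

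By Chevalley's lemma, each $R/\mathfrak m^i$ is a quotient of some $R_{i'}$. So $A_i:=\Phi(R/\mathfrak m^i)$ surjects onto $\Phi(k)$. By induction on the length, $A_i\otimes M\to\Phi(M)$ is surjective for every finite $R/\mathfrak m^i$-module $M$. Thus $\Phi$ is exact on these modules, $\Phi(M)=A_i\otimes M$, and $A_i$ is flat over $R/\mathfrak m^i$.

Now (13.3) gives $H^0(G,\mathcal O_X/\mathfrak m^i)=A_i$. By the local criterion of flatness, $X$ is flat along $G$, and $X_s=X^H_s$ there.

On the smooth locus, $D$ extends to a relative Cartier divisor since $S$ is reduced [Kol19, Sec. 2]. As in (14), the fibers of the closure of $D$ are supported on the closures of the $D_s$. So the mild points form an open set satisfying (2.1), and the model is M-flat.

Over $S_{\mathbb Q}$ we have shown that $X$ is flat with $S_2$ fibers. The fibers are slc by adjunction, and $D$ is K-flat by [Kol19, 6]. ∎

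## 3. Algebraization of formal families

A formal deformation of the non-proper variety $U$ need not be algebraic. We show that it is algebraic if it becomes so after a proper cover.

**20** (Set-up). Fix a stable family $X_W\to W$. Let $(R,\mathfrak m,k)$ be a complete Noetherian local ring, with $k$ finite of characteristic $p$. Suppose that we are given

1. compatible stable families $X_i$ over $R/\mathfrak m^i$, with mild loci $U_i$,
2. a projective $R$-scheme $Y$ such that $R\to H^0(Y,\mathcal O_Y)$ is injective, and
3. a morphism $Y\to W$, with compatible isomorphisms between the two induced families over the schemes $Y_i:=Y\otimes R/\mathfrak m^i$.

The $U_i$ form a formal scheme $\hat U$ that is flat over $R$. For a finite $R$-module $M$, set
$$\Gamma(M):=\textstyle\bigoplus_{m\geq0}H^0(\hat U,L^m\otimes M).$$
This functor is left exact, and $\Gamma(k)$ is the section ring of $X_1$. Write $U_Y:=U_W\times_WY$. For a coherent sheaf $\mathcal G$ on $Y$ we have
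$$\Gamma\bigl(H^0(Y,\mathcal G)\bigr)_m=\varprojlim H^0(U_i\times_RY,L^m\otimes\mathcal G)=H^0(U_Y,L^m\otimes\mathcal G).\tag{20.4}$$
The first equality follows from the flatness of $U_i$ and the theorem on formal functions. It holds for every projective $R$-scheme. By (13.1), the second equality says that $\varprojlim\operatorname{Hom}_Y(Q,\mathcal G/\mathfrak m^i)=\operatorname{Hom}_Y(Q,\mathcal G)$, which holds since $Q=Q(L^m)$ is coherent.

**Theorem 21.** *In the situation of (20), the following hold.*

1. *Every homogeneous element of $\Gamma(k)$ of positive degree has a power that lifts to $\Gamma(R)$.*
2. *If $R$ is reduced, then the system $(X_i)$ is induced from a stable family over a finitely generated subring $R_0\subset R$. Every pair occurring over $R_0$ also occurs over $W$.*

We use induction on $\dim R$. In each dimension we prove (1) for reduced $R$, then (2), and then (1) in general. The first step adapts the lifting argument of [Kee99]; see also [CT20].

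**22** (Proof of (21.1) for reduced $R$). We may assume that $\dim R>0$. The morphism $Y\to\operatorname{Spec}R$ is surjective. Take the closure of a closed point in each generic fiber, and form their disjoint union. Repeat components so that the generic degree $d$ is constant.

By [RG71], this scheme is flattened by a blow-up $Y'$ of $\operatorname{Spec}R$ along an ideal $I\subset\mathfrak m$ with $\dim R/I<\dim R$. We obtain a finite, flat morphism $Y''\to Y'$ of degree $d$ and a morphism $Y''\to Y$. Let $E\subset Y''$ be the Cartier divisor defined by $I$. Then $-E$ is ample over $R$.

Let $X''$ be the scheme-theoretic closure of $U_{Y''}$ in $X_W\times_WY''$. Let $\mathcal L$ be a $W$-ample line bundle on $X_W$ extending a power of $L$.

Denote the closed fiber of $Y''$ by $F$. The hull pull-back of $X_W$ to $F$ is $X_1\times_kF$, where $\mathcal L$ is pulled back from an ample line bundle on $X_1$. By (14), $\mathcal L$ is nef on the closed fiber of $X''$, hence nef over $R$. Moreover, $\mathcal L(-aE)$ is ample over $R$ for some $a$.

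By Fujita vanishing over a Noetherian ring [Klr03, 1.5], there are arbitrarily large $\ell$ such that $H^1(X'',\mathcal L^b(-\ell E))=0$ for all $b\geq\ell$. Thus
$$H^0(X'',\mathcal L^b)\to H^0(X''\times_{Y''}\ell E,\mathcal L^b)\quad\text{is surjective for } b\ge\ell.\tag{22.1}$$
Choose $\ell$ so large that also $H^0(Y',I^\ell\mathcal O_{Y'})=I^\ell$. Then $R/I^\ell$ embeds in $H^0(\ell E,\mathcal O)$, and
$$R=H^0(Y',\mathcal O)\times_{H^0(Y',\mathcal O/I^\ell)}R/I^\ell .\tag{22.2}$$

By induction, applied to $R/I^\ell$ and $\ell E$, a power of the given element lifts to some $s\in\Gamma(R/I^\ell)$. By (20.4), $s$ gives a section on $U_{\ell E}$. After replacing $s$ by a power, (15.1) and (22.1) extend this to a section $s''$ on $X''$.

Take the norm of $s''$ along the finite, flat maps $U_i\times Y''\to U_i\times Y'$. We get an element of $\Gamma(H^0(Y',\mathcal O))$ that agrees with $s^d$ modulo $I^\ell$. By (22.2) and left exactness, $s^d$ lifts to $\Gamma(R)$. ∎

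**23** (Proof of (21.2)). By (22), there are $s_0,\dots,s_n\in\Gamma(R)_m$ without common zeros on $X_1$. Using (20.4), they define finite morphisms from the $X_i$ and from $X^H_Y$ to $\mathbb P^n$ over the respective bases.

Let $P^\circ\subset\mathbb P^n_R$ be the complement of the image of $X^H_Y\setminus U_Y$. The closed fiber of this image is the image of $X_1\setminus U_1$. Hence $P^\circ$ is big. The direct images of the $\mathcal O_{U_i}$ form a locally free algebra $\hat{\mathcal A}$ on the formal completion of $P^\circ$. Its pull-back to $Y$ is the completion of a locally free algebra $\mathcal A_Y$ on $P^\circ_Y$.

For a finite $R$-module $M$, let $\mathcal A(M)$ be the quasi-coherent sheaf on $P^\circ$ associated with the graded $R[x_0,\dots,x_n]$-module $\bigoplus_b\Gamma(M)_{bm}$. Call $M$ *good* if $\mathcal A(M)$ is coherent and the natural map from its completion to $\hat{\mathcal A}\otimes M$ is an isomorphism. We note two properties.

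1. The kernel of a map between good modules is good. Indeed, $\mathcal A(-)$ is left exact, while completion and $\hat{\mathcal A}\otimes-$ are exact.
2. For every coherent $\mathcal G$ on $Y$, the module $H^0(Y,\mathcal G)$ is good. Indeed, by (20.4), $\mathcal A(H^0(Y,\mathcal G))$ is the direct image of $\mathcal A_Y\otimes\mathcal G$ under the proper map $P^\circ_Y\to P^\circ$. The theorem on formal functions gives its completion.

*Claim 23.3.* Every $R$-submodule of $H^0(Y,\mathcal O_Y)$ is good.

If not, let $M$ be a maximal counterexample. Choose a larger submodule $M'$ with $M'/M\cong R/\mathfrak p$ for some prime $\mathfrak p$. Since $Y\to\operatorname{Spec}R$ is surjective, $R/\mathfrak p$ embeds in $H^0(Y,\mathcal O_Y/\mathfrak p)$. So $M$ is the kernel of a map of good modules $M'\to H^0(Y,\mathcal O_Y/\mathfrak p)$, a contradiction. (A similar dévissage appears in [Tak08].)

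In particular $R$ is good, so $\hat{\mathcal A}$ is the completion of the coherent algebra $\mathcal A:=\mathcal A(R)$. The same argument, applied to $\mathcal O(-D)$, algebraizes the ideal of $D$.

Shrink $P^\circ$ around its closed fiber. It stays big by semicontinuity. We may then assume that $\mathcal A$ is locally free, and that $V:=\operatorname{Spec}\mathcal A$ with its divisor satisfies (2.1). By (13.3), $\mathcal A$ extends to a coherent algebra on $\mathbb P^n_R$, and this compactifies $V$. By (13.1), the formal isomorphism $L^m\cong\mathcal O_V(1)$ and its inverse are algebraic. We have thus found a model $X_R$ that induces the $X_i$.

By (16) and Grothendieck's existence theorem, the isomorphisms (20.3) come from an isomorphism between the pull-backs of $X_R$ and $X_W$ to $Y$. All these data descend to a finitely generated subring $R_0\subset R$ and a projective, surjective morphism $Y_0\to\operatorname{Spec}R_0$.

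Every trait over $R_0$ lifts to $Y_0$ after a finite extension. So the model over $R_0$ is locally stable, hence a stable family by (4). ∎

**24** (Proof of (21.1) in general). Apply (22) and (23) to $R_{\rm red}$ and $Y_{\rm red}$. Then (21.1) holds for $R_{\rm red}$, and (15.2) applies to modules over $R_{\rm red}$.

Filter $\mathcal O_Y$ by the powers of its nilradical. It is enough to treat the following step. Let $\mathcal J\subset\mathcal O_Y$ be a square zero ideal that is killed by the nilradical, and let $R'$ be the image of $R$ in $H^0(Y,\mathcal O_Y/\mathcal J)$. Given $s\in\Gamma(R')_m$ with $m$ sufficiently divisible, we must lift a power of $s$ to $\Gamma(R)$.

Let $C$ be the product of the coordinate rings of a finite affine cover of $Y$, and let $J\subset C$ be the ideal given by $\mathcal J$. Choose $a$ so that (15.2) holds over both $C$ and $R_{\rm red}$. By (20.4), $s$ gives a section over $C/J$, and $p^as$ lifts to a section $\sigma$ over $C$.

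Let $\bar R_i$ and $J_i$ be the images of $R$ and $J$ in $C/\mathfrak m^iC$. The reduction $\sigma_i$ of $\sigma$ lies in $H^0(U_i,L^m\otimes(\bar R_i+J_i))$. The map
$$J_i\to(\bar R_i+J_i)/\bar R_i$$
is a surjection of $R_{\rm red}$-modules. So we can correct $p^a\sigma_i$ by a section of $L^m\otimes J_i$ to get a section of $L^m\otimes\bar R_i$. The result agrees with $p^{2a}s$ modulo $J_i$.

For each $i$ there are only finitely many such sections, since $k$ is finite. We can therefore choose them compatibly. The kernels of the maps $R\to\bar R_i$ have zero intersection by (20.2) and the theorem on formal functions. By Chevalley's lemma they define the topology of $R$, and the same holds for $R'$. Hence $qs$ lifts to $\Gamma(R)$, where $q=p^{2a}$.

The kernel of $R\to R'$ has square zero, so the obstruction $\delta$ to lifting is a derivation. Thus $\delta(s^q)=s^{q-1}\delta(qs)=0$. ∎

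## 4. Versal rings

**25** (The criterion of Emerton and Gee). Let $\mathcal F$ be a limit preserving étale stack over $\Lambda$. Assume that it has representable diagonal and satisfies the Rim–Schlessinger condition. Let $W$ be a scheme of finite type and $W\to\mathcal F$ a proper morphism. For $S\to\mathcal F$, write $W_S:=W\times_{\mathcal F}S$.

In [EG21, §§2.2, 3.2], the *scheme-theoretic image* $\mathcal Z\subset\mathcal F$ is defined and the following are proved.

1. At every point with values in a finite field, $\mathcal F$ has a profinite versal ring $A$. It need not be Noetherian.
2. The substack $\mathcal Z$ satisfies the Rim–Schlessinger condition. At a point of $\mathcal Z$, a versal ring is given by the image $R$ of $A$ in $\varprojlim H^0(W_{A'},\mathcal O)$, where $A'$ runs through the finite quotients of $A$.
3. If $S$ is of finite type and $W_S\to S$ is scheme-theoretically dominant, then $S$ factors through $\mathcal Z$.

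The criterion [EG21, Thm. 1.1.1] now reads as follows.

4. Assume that every such $R$ is Noetherian, and that its formal object comes from an object of $\mathcal Z(R)$. Then $\mathcal Z$ is an algebraic stack locally of finite type, it is closed in $\mathcal F$, and $W\to\mathcal Z$ is proper and surjective.

By (16) and (17), this applies to $\mathcal F=\mathcal M$.

**Proposition 26.** *Let $W$ be reduced and quasi-projective, and let $W\to\mathcal M$ be proper. Then each ring $R$ in (25.2) is Noetherian and reduced, and its formal family is part of a set of data as in (20).*

Proof. Let $(A,\mathfrak m,k)$ be the versal ring. Products of ideals in $A$ are understood to be closed. Let $\mathbf T$ be the space of first order deformations of the mild locus $(U,D)$ over $k$. It may be infinite dimensional. Dividing by superfluous variables, we may assume that $\mathfrak m/(\mathfrak m^2,p)=\mathbf T^*$.

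Each $W_{A'}$ is proper over $A'$ and finite over $W\times\operatorname{Spec}A'$, hence projective. Set $F:=W_k$.

*Claim 26.1.* For every $i$ there is an open ideal $\mathfrak a_i\supset\mathfrak m^i$ that vanishes on $W_{A'}$ for all finite quotients $A'$ of $A/\mathfrak m^i$.

Take $\mathfrak a_1=\mathfrak m$. Assume that $\mathfrak a=\mathfrak a_i$ has been found, and set $G_0:=W_{A/\mathfrak a}$. Let $A'$ be a finite quotient of $A/\mathfrak m^{i+1}$ that surjects onto $A/\mathfrak a$. Set $G:=W_{A'}$, with structure map $\alpha:A\to\mathcal O_G$. The ideal $J=\mathfrak a\mathcal O_G$ of $G_0$ is contained in $\mathfrak m^i\mathcal O_G$. So $J$ is an $\mathcal O_F$-module, and $\alpha$ kills $\mathfrak{ma}$.

The kernel of $\mathfrak a/\mathfrak{ma}\to\mathbf T^*$ lies in $(\mathfrak m^2,p)/\mathfrak{ma}$. This is a finitely generated module over the finite ring $A/\mathfrak a$, so the kernel is finite. Choose an open subspace $E\subset\mathfrak a/\mathfrak{ma}$ that embeds in $\mathbf T^*$, and a continuous retraction $\rho:\mathbf T^*\to E$. The ring $\bar A:=(A/\mathfrak{ma})/E$ is finite, and $\rho$ gives an isomorphism
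$$A/\mathfrak{ma}\cong\bar A\times_k(k\oplus E).$$

In particular $\bar A$ is a subring of $A/\mathfrak{ma}$, so $G$ is a scheme over $W\times\operatorname{Spec}\bar A$. Each of the two factors induces a family on $G$, and these families are identified over $G_0$.

From now on we work over a member of a fixed finite affine cover of $G_0$. The family over $F$ is the constant family $U\times F$. So two liftings across a square zero ideal $J$ that is an $\mathcal O_F$-module differ by a class in $\mathbf T\otimes_kJ$, and this class is functorial. For our two families on $G$, the class is
$$\alpha|_E\circ\rho\in\operatorname{Hom}_{\rm cont}(\mathbf T^*,J)=\mathbf T\otimes J.\tag{26.2}$$

We bound it independently of $A'$. Embed $G_0$ as a closed subscheme, with ideal $\mathcal N$, in a smooth $(W\times\operatorname{Spec}\bar A)$-scheme $P$. Let $P_1\subset P$ be defined by $\mathcal N^2+\mathfrak m\mathcal N$. The two families on $P_1$ differ by a class in $\mathbf T\otimes\mathcal N\mathcal O_{P_1}$. This is a finite sum of tensors, so it involves only a finite dimensional subspace $\mathbf T'\subset\mathbf T$.

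By smoothness, $G_0\to P$ extends to $G$, and the extension factors through $P_1$. Therefore the class (26.2) lies in $\mathbf T'\otimes J$. So $\alpha$ kills $\rho(\mathbf T'^\perp)$, an open subspace of $E$ that does not depend on $A'$. This proves the claim.

Set $Y_i:=W_{A/\mathfrak a_i}$. By the claim, $Y_i\subset Y_{i+1}$ is defined by $\mathfrak m^i$, and the $Y_i$ are cofinal among the $W_{A'}$. Choose $t_1,\dots,t_e\in\mathfrak m$ generating $\mathfrak m/\mathfrak a_2$. They generate the ideal of $F$ in every $Y_i$.

Thus $(Y_i)$ is a projective, adic formal scheme over $\Lambda':=\mathbb W(k)[[t_1,\dots,t_e]]$, where $\mathbb W(k)$ is the ring of Witt vectors. An ample line bundle comes from $W$. By Grothendieck's existence theorem, $(Y_i)$ is the completion of a projective $\Lambda'$-scheme $Y$, and the maps $Y_i\to W$ come from a morphism $Y\to W$.

The ring $R$ is a $\Lambda'$-subalgebra of the finite $\Lambda'$-algebra $H^0(Y,\mathcal O_Y)$. So $R$ is Noetherian, and we are in the situation of (20).

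Finally, versality of $A$ says that $Y\to W$ is formally smooth at closed points. At a point with residue field $k'\neq k$, one replaces an Artin ring $C$ by $C\times_{k'}k$ and uses the Rim–Schlessinger condition. Since $W$ is reduced and excellent, $Y$ is reduced. Hence so is $R$. ∎

## 5. Representability theorems

The next result passes from reduced base schemes to arbitrary ones.

**Proposition 27.** *Let $\mathcal Z\subset\mathcal M$ be a closed substack that is algebraic and of finite type. Let $S\to\mathcal M$ be a stable family, with $S$ of finite type, such that $S_0:=S\times_{\mathcal M}\mathcal Z\to S$ is surjective. Then $S$ factors through a closed algebraic substack $\mathcal Z'\subset\mathcal M$ of finite type that is a nilpotent thickening of $\mathcal Z$.*

Proof. We may assume that $S$ is affine. By induction on the order of nilpotence, we may also assume that the ideal of $S_0$ has square zero.

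The morphism $S_0\to\mathcal Z$ is affine. So the push-out $\mathcal P:=\mathcal Z\amalg_{S_0}S$ exists as an algebraic stack, and flat families glue over it [Hal17, App. A]. It is a square zero extension of $\mathcal Z$ by a quasi-coherent sheaf. The mild loci glue to a flat, finitely presented pair $(U,D)$ over $\mathcal P$. The universal property of push-outs gives a compatible morphism $\mathcal P_{\mathbb Q}\to\mathcal{SP}_{\mathbb Q}$.

By [Ryd15, Thm. D], $\mathcal P$ is a limit of stacks $\mathcal P_\lambda$ of finite type, with affine projections. We may take the projections to be scheme-theoretically dominant. For large $\lambda$, the map $\mathcal Z\to\mathcal P_\lambda$ is a closed immersion, and its ideal then has square zero. For large $\lambda$, the pair $(U,D)$ and the morphism to $\mathcal{SP}_{\mathbb Q}$ also descend. By (17) we get a factorization $S\to\mathcal P_\lambda\to\mathcal M$.

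The second map need not be a monomorphism. To correct this, set $\mathcal P^0:=\mathcal P_\lambda\times_{\mathcal M}\mathcal Z$. It is a closed substack of $\mathcal P_\lambda$ containing $\mathcal Z$. Let $\mathcal I$ be its ideal. The projection $\mathcal P^0\to\mathcal Z$ is a retraction of a square zero extension, hence finite. Put
$$\mathcal Z':=\mathcal Z\amalg_{\mathcal P^0}\mathcal P_\lambda .$$
This is a square zero extension of $\mathcal Z$ by the coherent sheaf $\mathcal I$, so it is of finite type. Gluing as before gives $\mathcal P_\lambda\to\mathcal Z'\to\mathcal M$.

Let $\mathcal K\subset\mathcal I$ be the ideal of $\mathcal Z'\times_{\mathcal M}\mathcal Z$ in $\mathcal Z'$. Pulling back to $\mathcal P_\lambda$, we see that $\mathcal K$ generates $\mathcal I$ over $\mathcal O_{\mathcal P_\lambda}$. This ring acts on $\mathcal I$ through $\mathcal O_{\mathcal Z}$, so $\mathcal K=\mathcal I$. That is, $\mathcal Z'\times_{\mathcal M}\mathcal Z=\mathcal Z$.

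Now take any $T\to\mathcal M$ with $T$ of finite type, and set $T_0:=T\times_{\mathcal M}\mathcal Z$. Then $T\times_{\mathcal M}\mathcal Z'$ is a finite type thickening of $T_0$, hence a finite $T$-scheme. Its restriction to $T_0$ is $T_0$. By Nakayama's lemma it is a closed subscheme of $T$. Thus $\mathcal Z'\to\mathcal M$ is a closed immersion. ∎

**28** (Proof of Theorem 7). By Chow's lemma, there is a proper surjection $W'\to W$ with $W'$ reduced and quasi-projective. Let $\mathcal Z$ be the scheme-theoretic image of $W'\to\mathcal M$.

By (26), the versal rings $R$ of $\mathcal Z$ are Noetherian and reduced. By (21.2), the formal family over $R$ is induced from a stable family over a reduced, finitely generated ring $R_0$ such that $W'_{R_0}\to\operatorname{Spec}R_0$ is surjective. This family lies in $\mathcal Z$ by (25.3).

Thus (25.4) applies, and $\mathcal Z$ is a closed algebraic substack of $\mathcal M$. It is of finite type since $W'$ surjects onto it, and its diagonal is finite by (16).

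By (27), $W$ factors through a thickening $\mathcal Z'$ of $\mathcal Z$. Let $\mathcal M_W$ be the scheme-theoretic image of $W$ in $\mathcal Z'$. This proves (7.1). Applying (27) to $\mathcal M_W$ gives (7.2). ∎

**29** (Proof of Theorem 9). Applying (3.1) to a constant trait shows that every geometric point of $\mathcal M$ is a stable pair.

Assume (9.1). Start with the family in (8.1). Apply (8.2) to the irreducible components of its base, and continue by Noetherian induction. We get a locally stable model over a reduced, projective $B$-scheme $W$, over which all stable pairs of volume $v$ occur. It is a stable family by (4), and $\mathbf M:=\mathcal M_W$ satisfies (9.2) by (7).

Conversely, assume (9.2). By [Ryd15, Thm. B] and Chow's lemma, there is a proper surjection $W\to\mathbf M$ from a reduced, projective $B$-scheme. This gives boundedness. The generic fiber in (8.2) is a $K$-point of $\mathbf M$. It lifts to $W$ after a finite extension $K'/K$. Any projective, integral $B$-scheme with function field $K'$ on which this lift is a morphism gives stable reduction.

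Now let $\mathbf M$ be as in (9.2). Its diagonal is finite by (16), so it has a proper coarse moduli space [KM97]. The closed immersion $\mathbf M\to\mathcal M(v)_B$ is surjective. Hence every stable family over a reduced base factors through $\mathbf M$, and by (4) these are all the locally stable models. By (27) we can enlarge $\mathbf M$ to contain any given stable family.

Finally, let $B=\operatorname{Spec}\Lambda$. Take a smooth atlas of finite type of $\mathcal{SP}_{\mathbb Q}(v)$. Spread out its universal family to a flat, M-flat model with $S_2$ fibers over a $\Lambda$-scheme $S$ of finite type.

Consider the scheme of isomorphisms between this model and the family over $W$. It is proper and surjective over $S_{\mathbb Q}$, hence also over $S$ after inverting an integer in $\mathcal O_S$. The model over $S$ is then locally stable, so it is a stable family.

Enlarge $\mathbf M$ to contain it. Then $\mathcal{SP}_{\mathbb Q}(v)\subset\mathbf M_{\mathbb Q}$, and the reverse inclusion holds by (3.3). ∎
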